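# Singular wave systems with polynomial nonlinearities: convergence of the Picard series and sharp thresholds in the quadratic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure local well-posedness for systems of wave and fractional Klein–Gordon equations on $\mathbb T^d$, $d\ge3$, with arbitrary polynomial nonlinearities and Gaussian noise or data, in negative regularity. For Zhao's two-speed system with white noise we lower the condition $\alpha>12/13$ to $\alpha>3/4$. For the quadratic wave equation of Gubinelli, Koch and Oh we allow noise rougher than white by any amount less than a quarter of a derivative. Both thresholds are sharp, in the sense that a Picard iterate diverges at and beyond them. For wave equations of degree $p\ge3$ we reach every regularity above $-1/(p-1)$, including for energy-supercritical powers. The proof sums the entire Picard series by cutting each tree into pieces of bounded size.

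## 1. Introduction

### 1.1 The problem

Let $d\ge3$, $0<\alpha\le1$ and $c_1,\dots,c_J>0$. Put $\omega_j(k)=(1+c_j^2|k|^{2\alpha})^{1/2}$. On $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized measure, consider
$$
\begin{aligned}
(\partial_t^2+\omega_j(D)^2)u_j&=F_j(u)+\kappa\langle D\rangle^\beta\xi_j,\\
(u_j,\partial_tu_j)|_{t=0}&=y_j+\kappa'\langle D\rangle^\beta\big(\omega_j(D)^{-1}\zeta_j,\ \zeta_j'\big).
\end{aligned}\tag{1.1}
$$
The $\xi_j$ are space-time white noises and the $\zeta_j,\zeta_j'$ are spatial white noises, all real and independent. The data $y$ are deterministic, and $\kappa,\kappa'\in\mathbb R$. Each $F_j$ is a real polynomial whose monomials have degrees between $2$ and $p$. Thus (1.1) contains both the stochastically forced problem and the random data problem.

Let $\Psi$ be the solution for $F=0$, $y=0$. The spatial Fourier coefficients of the covariance of $\Psi_j$ are, for $s\le t$ and $\omega=\omega_j(k)$,
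$$
C_j(t,s,k)=\frac{\langle k\rangle^{2\beta}}{\omega^2}\Big[\Big(\frac{\kappa^2s}2+\kappa'^2\Big)\cos((t-s)\omega)+\kappa^2\,\frac{\sin((t-s)\omega)-\sin((t+s)\omega)}{4\omega}\Big].\tag{1.2}
$$
So $\Psi$ has Hölder–Besov regularity just below $-\rho$, where
$$\rho=\tfrac d2-\alpha+\beta .$$
We study the singular case $\rho>0$. The question is how large $\rho$ can be.

### 1.2 Previous results

**Two speeds.** Take $d=3$, $F_1=F_2=u_1u_2$, $c_1\ne c_2$ and $\beta=0$. Zhao [18] proved convergence of the Galerkin approximations for $12/13<\alpha\le1$, and left the optimal threshold open. For a wave–Klein–Gordon analogue on $\mathbb R^3$, with $\alpha=1$, Zhao [19] later reached $\beta<1/8$.

**The quadratic wave equation.** Take $\alpha=1$ and $F=u^2$. Gubinelli, Koch and Oh [10] solved the case $d=3$, $\beta=0$. Oh and Okamoto [13] showed that the first nonlinear Picard iterate diverges when $\rho\ge d/4$. In dimension two this threshold is attained [8, 13], and the regime beyond it is studied in [12]. I know of no sharp result for $d\ge3$.

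**Higher powers.** For the cubic wave equation on $\mathbb T^3$, Oh, Wang and Zine [15] treated $\rho<1/2$, building on Bringmann [2]. Bringmann, Deng, Nahmod and Yue [3] treated Gibbs data, for which $\rho=1/2$. For higher powers in $d\ge3$, the results I know follow Burq and Tzvetkov [4] and require positive regularity; see for example [14, 17].

**General theory.** For Schrödinger equations, random tensors [6] give a theory for general powers and dimensions. For wave equations with $d\ge3$, the heuristics of Deng, Nahmod and Yue [7] give the thresholds $\rho<\min(3/2,d/4)$ when $p=2$, and $\rho<\min\big(\frac3{2(p-1)},\frac{d+1}{2p}\big)$ when $p\ge3$. Rigorous results have been obtained one equation at a time.

### 1.3 Results

Let $\chi:\mathbb R^d\to[0,1]$ be even, compactly supported, and equal to $1$ on the closed unit ball. For $\Lambda\in\mathbb N$ put $\pi_\Lambda=\chi(D/\Lambda)$ and $\Psi_\Lambda=\pi_\Lambda\Psi$. Put also $\tilde\pi_\Lambda=\tilde\chi(D/\Lambda)$, where either $\tilde\chi=\chi$ (the Galerkin scheme) or $\tilde\chi=1$. Wick ordering is defined by
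$$:\!F_j(u)\!:\;=\Big[\exp\Big(-\tfrac12\sum_l\mathbb E[\Psi_{l,\Lambda}(t,x)^2]\,\partial_{u_l}^2\Big)F_j\Big](u).$$
The regularized problem is
$$
(\partial_t^2+\omega_j(D)^2)u_{j,\Lambda}=\tilde\pi_\Lambda\!:\!F_j(u_\Lambda)\!:-\,\gamma_{j,\Lambda}(t)+\kappa\,\pi_\Lambda\langle D\rangle^\beta\xi_j,\tag{1.3}
$$
with $\pi_\Lambda$ applied to the data in (1.1).

Call a quadratic $F$ *separated* if $c_j\ne c_l$ for every monomial $u_ju_l$ occurring in it. Wick ordering does not change a separated $F$. We assume one of the following.

- **(A)** $p\ge3$ and $0<\rho<\alpha/(p-1)$.
- **(B)** $p=2$, $F$ is separated, and $0<\rho<\alpha$.
- **(C)** $p=2$, $0<\rho<\min(\alpha,d/4)$, and $\chi$ is Lipschitz.

Fix $s_0>d/2$, and let $\|y\|$ be the norm in $(H^{s_0}\times H^{s_0-\alpha})^J$. Write $\mathcal C^s=B^s_{\infty,\infty}$.

**Theorem 1.** *Assume (A), (B) or (C). There are deterministic continuous functions $\gamma_{j,\Lambda}$, constants $C,\varepsilon_0>0$, and a random variable $K\ge1$ with all moments finite, such that almost surely the following holds for every $y$, with $T=(K(1+\|y\|))^{-C}$.*

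1. *For every $\Lambda$, the solution $u_\Lambda$ of (1.3) exists on $[0,T]$.*
2. *As $\Lambda\to\infty$, $u_\Lambda-\Psi_\Lambda$ converges in $C([0,T];\mathcal C^{-\rho+\varepsilon_0})$.*
3. *The limit is the sum of an absolutely convergent tree series. On common time intervals it is independent of $\chi,\tilde\chi$ and locally Lipschitz in $y$.*

*One may take $\gamma=0$ if $F$ is odd, if (B) holds, or if $p=2$ and $\rho<3\alpha/4$.*

It is standard that $\Psi_\Lambda\to\Psi$ almost surely in $C([0,1];\mathcal C^{-\rho-\varepsilon})$ for every $\varepsilon>0$. So $u_\Lambda$ itself converges in that regularity on $[0,T]$.

For the converse take $\kappa=1$, $\kappa'=0$, $y=0$ and $\gamma=0$. Replace $F$ by $\lambda F$ and expand $u_\Lambda=\Psi_\Lambda+\lambda u^{(1)}_\Lambda+\lambda^2u^{(2)}_\Lambda+\cdots$. Under (B) or (C), the proof of Theorem 1 shows that $u_\Lambda^{(1)}$ and $u_\Lambda^{(2)}$ converge almost surely.

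**Theorem 2.** *Fix $t\in(0,1]$. In each case below, the indicated random variables have second moments tending to infinity as $\Lambda\to\infty$, and they are not tight.*

*(a) $F=u^2$ and $\rho\ge d/4$: the spatial mean of $u^{(1)}_\Lambda(t)$.*

*(b) $\rho\ge\alpha$, and either $F=u^2$, or $F_1=F_2=u_1u_2$ with $c_1\neq c_2$: the spatial mean of $u^{(2)}_\Lambda(t)$.*

The main special cases are these.

| Equation | Previously known | This paper |
|---|---|---|
| Two speeds, $d=3$, white noise, no counterterm | $\alpha>12/13$ [18] | $\alpha>3/4$, sharp |
| Two speeds, $d=3$, $\alpha=1$, no counterterm | $\beta<1/8$ for an analogue on $\mathbb R^3$ [19] | $\beta<1/2$, sharp |
| Wick-ordered quadratic wave equation, $d=3$ | $\beta=0$ [10] | $\beta<1/4$, sharp |
| Quadratic wave equation, $d\ge4$ | divergence for $\rho\ge d/4$ [13] | $\rho<1$, sharp |
| Wave equations of degree $p\ge3$, $d\ge3$ | individual cases, as above | $\rho<1/(p-1)$ for all $p,d$ |

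For $p=2$ this confirms the threshold of [7] in dimensions $3$ and $4$. For the forced equation with $d\ge5$, Theorem 2(b) gives an obstruction before that threshold is reached.

**Scope.** "Sharp" is meant in the sense of Theorem 2, as in [13]. Theorem 2 does not exclude a limit after further renormalization. I do not claim that (A) is optimal, and it does not include the endpoint treated in [3]. The deterministic part of the data is assumed smoother than in [10, 18]. Uniqueness is uniqueness of the limit of the regularized solutions.

### 1.4 Method

Expand the solution in trees, with a dyadic frequency label on every Duhamel integral and every noise factor. Let $W$ be the product of the labels. For each fixed tree shape we prove a bound with a gain $W^{-\eta}$, where $\eta>0$ does not depend on the shape. This bound remains valid when some leaves are replaced by arbitrary functions with summable Fourier coefficients.

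The constants in these bounds grow with the shape, so they cannot be summed directly. Instead we cut each large tree into pieces and treat the output of one piece as an arbitrary input of the next. A cut at frequency $N$ costs $N^{d+3}$. There are $n$ disjoint ways to cut at every $n$-th generation, so one of them costs at most $W^{(d+3)/n}$. For large fixed $n$ the gain absorbs this cost. Thus finitely many shapes control the whole series. No Strichartz estimate or fixed point argument is needed, which is why deterministic supercriticality plays no role.

The choice among shifted cuts is Baker's device from graph algorithms [1]. Power series solutions appear in Christ [5] and, for parabolic equations, in Duch [9]. Power counting with a spanning tree adapted to the scales is classical; see [16]. Lemma 6 is a variant of the counting estimates in [2, 3, 10, 18]. The symmetrization in Section 5 is the sine cancellation of [10, 2], and the use of the speed gap follows [18].

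We use two standard Gaussian facts [11]. The first is the product formula for Wick products. The second is hypercontractivity: $\|X\|_{L^r}\le(r-1)^{m/2}\|X\|_{L^2}$ for $r\ge2$ and $X$ in the Wiener chaoses of order at most $m$.

## 2. Trees

Let $1=\sum_N\varphi_N$, $N\in\{1,2,4,\dots\}$, be a standard smooth even Littlewood–Paley partition. Each $\varphi_N$ is supported in $|k|\le2N$, and also in $|k|\ge N/2$ if $N\ge2$. Put $P_N=\varphi_N(D)$. Let $S_j(t)$ be the linear propagator, and let
$$I_jf(t)=\int_0^t\frac{\sin((t-s)\omega_j(D))}{\omega_j(D)}f(s)\,ds.$$
Write $F_j(u)=\sum_{m=2}^p\sum_{j_1,\dots,j_m}F_{j;j_1\dots j_m}u_{j_1}\cdots u_{j_m}$ with symmetric coefficients. Set
$$\delta=\alpha-(p-1)\rho>0,\qquad n_0=\lceil2\rho/\delta\rceil .$$

A *shape* is a finite ordered rooted tree with three kinds of nodes:

- *vertices*, which have between $2$ and $p$ children;
- *noise leaves*;
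- *slots*, which are the remaining leaves.

The root is a vertex. Every node has a colour in $\{1,\dots,J\}$. A vertex of colour $j$ whose children have colours $j_1,\dots,j_m$ must have $F_{j;j_1\dots j_m}\ne0$.

A *tree* $\tau$ is a shape with a dyadic label on each vertex and each noise leaf. Let $|\tau|$ be the number of vertices, $N_\tau$ the root label, and $W_\tau$ the product of all labels. A vertex is *small* if the subtree rooted at it has no slot and at most $n_0$ vertices.

Given a continuous function $z_a(t,x)$ for each slot $a$, assign values to nodes recursively. A slot has value $z_a$. A noise leaf of colour $j$ and label $N$ has value $P_N\Psi_{j,\Lambda}$. At a vertex $v$ of colour $j$, put
$$f_v=F_{j;j_1\dots j_m}\;\Big(:\!\prod_{\text{noise children}}\text{value}\!:\Big)\prod_{\text{other children}}\text{value},$$
and give $v$ the value
$$I_j\tilde\pi_\Lambda P_{N_v}\big(f_v-\mathbf 1_{v\text{ small}}\,\mathbb Ef_v\big).$$
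Let $U^\Lambda_\tau[z]$ be the value of the root.

Expectations are taken only in subtrees without slots. So $U_\tau^\Lambda$ is a pathwise multilinear map, and random inputs may be inserted into it. Its values on $[0,T]$ depend only on the inputs on $[0,T]$. For $\Lambda\ge2W_\tau$ it is independent of $\Lambda$, $\chi$ and $\tilde\chi$.

Define
$$\gamma_{j,\Lambda}(t)=\sum\mathbb Ef_{\rm root}(t,x),\tag{2.1}$$
where the sum runs over trees with a small root of colour $j$, the root label being ignored. For fixed $\Lambda$ the sum is finite. It is independent of $x$ by stationarity.

**Proposition 3.** *There is $\eta>0$, independent of the shape, with the following property. For every shape there is a constant $C$ such that*
$$\big\|\partial_t^\nu U^\Lambda_\tau[z](t,x)\big\|_{L^2(\Omega)}\le C\,N_\tau^{\rho+\nu\alpha}\,W_\tau^{-3\eta}$$
*for all labels, all $\Lambda$, $\nu\in\{0,1\}$, $(t,x)\in[0,1]\times\mathbb T^d$, and all plane wave inputs $z_a=e^{i(\theta_at+q_a\cdot x)}$ with $\theta_a\in\mathbb Z$, $q_a\in\mathbb Z^d$.*

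We prove this in Sections 4 and 5. First we deduce Theorem 1 with the counterterm (2.1).

## 3. Summing the series

Fix $0<\varepsilon<\min\big(\frac12,\frac12(s_0-\frac d2)\big)$. For $T\le1$ define
$$\|z\|_{X_T}=\inf\sum_{\theta\in\mathbb Z,\,q\in\mathbb Z^d}\langle\theta\rangle^\varepsilon\langle q\rangle^\varepsilon|z_{\theta,q}|,$$
the infimum being over representations $z=\sum z_{\theta,q}e^{i(\theta t+q\cdot x)}$ on $[0,T]\times\mathbb T^d$.

Multiplying by a smooth time cutoff gives $\|e^{\pm it\omega_j(q)+iq\cdot x}\|_{X_1}\lesssim\langle q\rangle^{2\varepsilon}$. By Cauchy–Schwarz,
$$\|S_j(\cdot)y_j\|_{X_1}\lesssim\|y\|.\tag{3.1}$$
If $U(0)=0$ and $U$ has spatial frequencies in $|k|\le2N$, then
$$\|U\|_{X_T}\lesssim N^{d+1}\|\partial_tU\|_{L^2([0,T]\times\mathbb T^d)}.\tag{3.2}$$
To see this, extend $U$ to $[T,2T]$ by reflection and by zero to the rest of $[-\pi,\pi]$. Then apply Cauchy–Schwarz in $\theta$.

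**Lemma 4.** *For each shape there is a random variable $K$ with all moments finite such that, almost surely, for all labels, all $\Lambda$, all $T\le1$ and all inputs,*
$$\|U^\Lambda_\tau[z]\|_{L^\infty([0,T]\times\mathbb T^d)}\le K\,N_\tau^\rho\,W_\tau^{-\eta}\prod_a\|z_a\|_{X_T},\tag{3.3}$$
$$\|U^\Lambda_\tau[z]\|_{X_T}\le K\,T^{1/4}N_\tau^{d+3}\,W_\tau^{-\eta}\prod_a\|z_a\|_{X_T}.\tag{3.4}$$

*Proof.* Let $r=\max(4,(d+1)/\eta)$. Let $K_0$ be the supremum of
$$N_\tau^{-\rho-\nu\alpha}\,W_\tau^{2\eta}\prod_a(\langle\theta_a\rangle\langle q_a\rangle)^{-\varepsilon}\;\big\|\partial_t^\nu U_\tau^\Lambda[z]\big\|_{L^r([0,1]\times\mathbb T^d)}$$
over labels, $\Lambda$, $\nu$ and plane wave inputs. Only $\Lambda\le2W_\tau$ need be considered. For large $r'\ge r$, bound the supremum by the $\ell^{r'}$ sum. Proposition 3 and hypercontractivity give
$$\mathbb EK_0^{r'}\lesssim\sum_{\text{labels}}W_\tau^{1-\eta r'}\sum_{\theta,q}\prod_a(\langle\theta_a\rangle\langle q_a\rangle)^{-\varepsilon r'}<\infty .$$

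Expand general inputs in plane waves. This extends them to $[0,1]$ without changing the output $U$ on $[0,T]$. By multilinearity,
$$\|\partial_t^\nu U\|_{L^r}\lesssim K_0N_\tau^{\rho+\nu\alpha}W_\tau^{-2\eta}\prod_a\|z_a\|_{X_T}.$$
Bernstein's inequality in $x$ and Sobolev's inequality in $t$ give
$$\|U\|_{L^\infty}\lesssim N_\tau^{(d+1)/r}\big(\|U\|_{L^r}+N_\tau^{-\alpha}\|\partial_tU\|_{L^r}\big).$$
This proves (3.3), since $N_\tau^{(d+1)/r}\le W_\tau^\eta$. The bound (3.4) follows from (3.2), Hölder's inequality and $\rho+\alpha\le2$. ∎

**Lemma 5 (cutting).** *There are an integer $V_*$ and a single random variable $K\ge1$ with all moments finite such that the following holds almost surely. If $KT^{1/4}\le1$, then for every tree, every $\Lambda$ and all inputs,*
$$\|U^\Lambda_\tau[z]\|_{L^\infty([0,T]\times\mathbb T^d)}\le T^{-1/4}\,(KT^{1/4})^{|\tau|/V_*}\,N_\tau^\rho\,W_\tau^{-\eta/2}\prod_a\|z_a\|_{X_T}.$$

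*Proof.* Fix an integer $n\ge2(d+3)/\eta$ and put $V_*=p^{n+n_0}$. Let $K$ be the maximum of $1$ and the variables of Lemma 4 for the finitely many shapes with at most $V_*$ vertices.

For $1\le l\le n$, let $\mathcal S_l$ be the set of non-root, non-small vertices of $\tau$ whose depth is congruent to $l$ modulo $n$. These sets are disjoint. So for some $l$,
$$\prod_{v\in\mathcal S_l}N_v\le W_\tau^{1/n}.\tag{3.5}$$
Detach each $v\in\mathcal S_l$ from its parent, leaving a slot in its place. This splits $\tau$ into trees $\tau_0,\dots,\tau_m$, where $\tau_0$ contains the root. We have $\prod_hW_{\tau_h}=W_\tau$.

A downward path in a piece contains at most $n$ vertices that are not small in $\tau$, followed by at most $n_0$ that are. Hence each piece has at most $V_*$ vertices, and $m+1\ge|\tau|/V_*$.

A vertex is small in its piece exactly when it is small in $\tau$. Indeed, no cut is made below a small vertex, and a subtree of a piece that has no slot is a full subtree of $\tau$. Therefore $U_\tau^\Lambda$ is the composition of the maps $U^\Lambda_{\tau_h}$.

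Apply (3.3) to $\tau_0$ and (3.4) to the other pieces:
$$\|U^\Lambda_\tau[z]\|_{L^\infty}\le K(KT^{1/4})^{m}\,N_\tau^\rho\,W_\tau^{-\eta}\prod_{v\in\mathcal S_l}N_v^{d+3}\prod_a\|z_a\|_{X_T}.$$
By (3.5), the product over $\mathcal S_l$ is at most $W_\tau^{\eta/2}$. ∎

**Proof of Theorem 1 with the counterterm (2.1).** Put $z_{j,\Lambda}=\pi_\Lambda S_j(\cdot)y_j$ in every slot of colour $j$. By (3.1), these inputs converge in $X_1$, with norms $\lesssim\|y\|$.

A shape with $V$ vertices has at most $pV+1$ nodes. There are at most $C^V$ such shapes, and for each one $\sum_{\text{labels}}W_\tau^{-\eta/4}\le C^V$. Since $N_\tau\le W_\tau$, Lemma 5 gives
$$\sum_{|\tau|=V}N_\tau^{-\rho+\eta/4}\sup_\Lambda\|U_\tau^\Lambda[z_\Lambda]\|_{L^\infty}\le T^{-1/4}\Big(C(1+\|y\|)^p(KT^{1/4})^{1/V_*}\Big)^V.\tag{3.6}$$
Take $T=(C'K(1+\|y\|))^{-4pV_*}$ with $C'$ large, so that the bracket is at most $1/2$. Define
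$$w_{j,\Lambda}=z_{j,\Lambda}+\sum_{\tau\text{ with root colour }j}U_\tau^\Lambda[z_\Lambda].$$

For fixed $\Lambda$, a nonzero term has $N_\tau\lesssim\Lambda|\tau|$. So the series converges absolutely in $C([0,T];H^{s_0})$, which is an algebra. For each monomial,
$$:\!\prod_a(\Psi_{j_a,\Lambda}+w_{j_a,\Lambda})\!:\;=\sum_{S}\Big(:\!\prod_{a\in S}\Psi_{j_a,\Lambda}\!:\Big)\prod_{a\notin S}w_{j_a,\Lambda}.$$
Insert the series and $\Psi_\Lambda=\sum_NP_N\Psi_\Lambda$. The recursive definition of the trees then gives
$$w_{j,\Lambda}=z_{j,\Lambda}+I_j\big(\tilde\pi_\Lambda\!:\!F_j(\Psi_\Lambda+w_\Lambda)\!:-\,\gamma_{j,\Lambda}\big).\tag{3.7}$$
Thus $\Psi_\Lambda+w_\Lambda$ solves (1.3) on $[0,T]$. It is the unique solution in $C([0,T];H^{s_0})$, by Gronwall's inequality.

Each term $U^\Lambda_\tau[z_\Lambda]$ converges uniformly as $\Lambda\to\infty$, to a limit independent of the cutoffs. By (3.6) and dominated convergence, $w_\Lambda$ converges in $C([0,T];\mathcal C^{-\rho+\varepsilon_0})$ with $\varepsilon_0=\min(\eta/4,\rho)$. Lipschitz dependence on $y$ follows from multilinearity, which costs a factor $pV$ in (3.6). ∎

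This argument applies to any inputs $z_\Lambda$ that converge in $X_1$ and have frequencies $O(\Lambda)$. We use this in Section 6.

## 4. A counting lemma

**Lemma 6.** *Uniformly in $N\ge1$, $\sigma\in\mathbb R$ and $b\in\mathbb Z^d$,*
$$\sum_{|k|\le N}\big\langle\sigma+\omega_j(k)\pm\omega_l(k+b)\big\rangle^{-1}\lesssim N^{d-\alpha}\Big(1+\frac N{\langle b\rangle}\Big)\log(2N).$$
*If the sign is $+$, or if $c_j\ne c_l$, the factor $1+N/\langle b\rangle$ may be omitted.*

*Proof.* Since $\alpha\le1$, each $\omega_j$ varies by $O(1)$ on unit cubes. So we may replace the sum by an integral over $k\in\mathbb R^d$, $|k|\le CN$.

The first bound is trivial if $b=0$. Otherwise use the coordinates $r=|k|$ and $r'=|k+b|$. After integrating out rotations about the axis $\mathbb Rb$, the volume element is
$$C_d\,h^{d-3}\,\frac{rr'}{|b|}\,dr\,dr',$$
where $h\le r$ is the distance to the axis. This density is $\lesssim N^{d-2}(1+N/|b|)$, and $r'$ ranges over an interval of length $O(N)$. On $[1,CN]$ we have $\omega_j'(r)\gtrsim N^{\alpha-1}$ and $\omega_j(r)\lesssim N^\alpha$. Hence, uniformly in $\sigma'$,
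$$\int_0^{CN}\langle\sigma'+\omega_j(r)\rangle^{-1}dr\lesssim N^{1-\alpha}\log(2N).$$
Multiplying these three bounds proves the first claim.

For the second claim, let $C_1$ be a large constant. The region $|k|\le C_1\langle b\rangle$ is covered by the first claim, with $N$ replaced by $\min(CN,C_1\langle b\rangle)$. Outside this region the radial derivative of the phase is
$$\alpha|k|^{\alpha-1}\big(c_j\pm c_l+o(1)\big),$$
where $o(1)\to0$ uniformly as $C_1\to\infty$. Since $c_j\pm c_l\ne0$, integration along rays gives $N^{d-1}N^{1-\alpha}\log(2N)$. ∎

## 5. Proof of Proposition 3

In this section implicit constants and powers of logarithms may depend on the shape. The exponent $\eta_0$ below may not. Write $W=W_\tau$.

### Step 1. Diagrams

By the product formula and induction, the value of a vertex is a sum over partial pairings of the noise leaves below it. Paired leaves are replaced by their covariance, and unpaired leaves form a Wick product. The Wick ordering in $f_v$ removes pairings between children of $v$. Subtracting $\mathbb Ef_v$ removes the complete pairings of the leaves below $v$.

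Hence $\mathbb E|\partial_t^\nu U^\Lambda_\tau[z](t,x)|^2$ is a sum over those complete pairings of the noise leaves of two copies of $\tau$ that satisfy:

- **(P1)** no two children of the same vertex are paired;
- **(P2)** for no small vertex are the leaves below it all paired among themselves.

Paired leaves have equal colours and comparable labels, or else the term vanishes.

Fix such a pairing. Form a connected multigraph $\Gamma$ on the vertices of the two copies. Each vertex $v$ has a time $t_v\in[0,t]$. Each line $e$ has a momentum $k_e\in\mathbb Z^d$, a kernel, a label $N_e$ and an exponent $a_e$. There are three types of line.

- A **Duhamel line** joins each non-root vertex $v$, of colour $j$, to its parent $v'$. It has $N_e=N_v$, $a_e=\alpha$, and kernel
$$\mathbf 1_{t_v<t_{v'}}\,\varphi_{N_v}(k)\,\tilde\chi(k/\Lambda)\,\frac{\sin((t_{v'}-t_v)\omega_j(k))}{\omega_j(k)}.$$
- A **covariance line** joins the parents $v,v'$ of two paired leaves with labels $N,N'$. It has $N_e=N$, $a_e=d-2\rho$, and kernel $\varphi_N(k)\varphi_{N'}(k)\chi(k/\Lambda)^2C_j(t_v,t_{v'},k)$.
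- The **root line** joins the two roots. It has $N_e=N_\tau$ and $a_e=2\alpha+2\rho$. Its kernel is $N_\tau^{-2\rho-2\nu\alpha}$ times the product of the two outermost Duhamel kernels, each differentiated $\nu$ times in $t$.

By (P1), no line joins a vertex to itself. Momentum is conserved at each vertex, with fixed sources $\pm q_a$ from the slots. The sources in the two copies are opposite. So the two output frequencies agree, which justifies using a single root line.

Let $\mathcal A$ be the product of the kernels and the slot factors $e^{\pm i\theta_at_v}$, integrated over the times and summed over the momenta. Since $\prod_eN_e\gtrsim W$, it suffices to prove
$$|\mathcal A|\lesssim\log^C(2W)\prod_eN_e^{-\eta_0}\tag{5.1}$$
with $\eta_0>0$ independent of the shape. Proposition 3 then holds with $\eta=\eta_0/7$.

### Step 2. Chords and selected chords

List the lines as $e_1,e_2,\dots$ in order of nonincreasing label. Let $\Gamma_n$ be the subgraph formed by the first $n$ lines. Call $e_n$ a *chord* if its endpoints are connected in $\Gamma_{n-1}$. The other lines form a spanning tree of $\Gamma$.

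Each chord $e=e_n$ closes a unique cycle $Z_e$ with this spanning tree. We have $Z_e\subset\Gamma_n$, so all labels on $Z_e$ are at least $N_e$. The chord momenta are free variables, and for each line $g$,
$$k_g=\text{const}+\sum_{\text{chords }e:\ g\in Z_e}\pm k_e.\tag{5.2}$$

We call certain cycles of length two, not containing the root line, *bubbles*.

- In case (A) there are no bubbles.
- In case (B) every such cycle is a bubble.
- In case (C) a bubble is such a cycle made of one Duhamel line and one covariance line.

The two lines of a bubble come from the two children of one of its endpoints, which we call its *top*. In case (B) they therefore have different speeds.

Go through the chords in order. *Select* $e=e_n$ if the component $H_e$ of $\Gamma_n$ containing it has no earlier selected chord, and one of the following holds:

- **(a)** $Z_e$ shares a line with $Z_{e'}$ for an earlier chord $e'$;
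- **(b)** condition (a) fails, and $Z_e$ is a bubble.

The graphs $H_e$, for selected $e$, are pairwise vertex-disjoint. Indeed, if two of them met, the later one would contain the earlier selected chord.

### Step 3. Each selected chord gains $N_e^{-\alpha}$

We claim that
$$|\mathcal A|\lesssim\log^C(2W)\ \prod_{e}N_e^{-a_e}\prod_{e\text{ chord}}N_e^{d}\prod_{e\text{ selected}}N_e^{-\alpha}.\tag{5.3}$$
Without the last product, this is the bound obtained by taking absolute values.

Split the time domain into simplices $\Delta$ according to the order of the $t_v$. On a simplex, (1.2) shows that each kernel is a sum of boundedly many terms
$$A_e(k_e)\,h_e\,e^{i(\pm t_v\pm t_{v'})\omega_e(k_e)}.$$
Here $h_e\in\{1,t_v,t_{v'}\}$, $\omega_e$ is the dispersion relation of the colour of $e$, and $|A_e|\lesssim N_e^{-a_e}\mathbf 1_{\operatorname{supp}\varphi_{N_e}}$. The total phase at $v$ is
$$\Phi_v=\text{const}+\sum_{e\ni v}\pm\omega_e(k_e).$$

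For a fixed monomial $h$ in the times and any $R\ge2$,
$$\Big|\int_\Delta h\,e^{i\sum_v\Phi_vt_v}\Big|\lesssim R^{-1/2}+\sum_\sigma\mu_\sigma\prod_v\langle\Phi_v+\sigma_v\rangle^{-1},\qquad\sum_\sigma\mu_\sigma\lesssim\log^CR,\tag{5.4}$$
where $\sigma$ runs over integer vectors and the weights $\mu_\sigma\ge0$ do not depend on $\Phi$.

To prove (5.4), write $\mathbf 1_\Delta$ as a product of factors $\mathbf 1_{(0,\pi)}(t_{v'}-t_v)$. Replace each factor by its $2\pi$-periodic Fourier sum of order $R$. These sums are uniformly bounded, have $L^2$ error $O(R^{-1/2})$, and have coefficients of $\ell^1$ norm $O(\log R)$. Expand a smooth periodic extension of $h$ in a Fourier series as well. The integral over the cube then factorizes, which gives (5.4).

Take $R$ to be a large power of $2W$. The contribution of $R^{-1/2}$ is then bounded by the right side of (5.3).

For each selected $e$ we will choose a vertex $v_*\in H_e$ and one or two *active* chords in $H_e$. Freeze all other chord momenta. The cycles of the active chords lie in $H_e$, and the graphs $H_e$ are vertex-disjoint. By (5.2), the sums belonging to different selected chords therefore factorize, once we bound the coefficients by their suprema and keep only the factors $\langle\Phi_{v_*}+\sigma_{v_*}\rangle^{-1}$ in (5.4).

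It remains to gain $N_e^{-\alpha}\log(2W)$ in each of these sums, uniformly in $\sigma$ and the frozen momenta. Write $N=N_e$. We may assume $N\ge2$.

**Type (a).** Start with $e$ and walk along $Z_e$. Stop at the first pair of consecutive lines $g,g'$ for which either

- $N_{g'}\ge16N_g$, or
- $g'\in Z_{e'}$ for an earlier chord $e'$.

Condition (a) ensures that we stop. Let $v_*$ be the vertex at which the walk passes from $g$ to $g'$. By construction $N\le N_g\lesssim N$, and $g$ lies on the cycle of no earlier chord.

As $k_e$ varies, only $k_g$ and $k_{g'}$ change among the momenta at $v_*$. Orient these lines along $Z_e$. Then $k_{g'}=k_g+b$, with $b$ independent of $k_e$. Use $k_g$ as the summation variable, with $|k_g|\le2N_g$. Lemma 6 gives
$$\sum_{k_e}\langle\Phi_{v_*}+\sigma_{v_*}\rangle^{-1}\lesssim N^{d-\alpha}\Big(1+\frac N{\langle b\rangle}\Big)\log(2N).$$

If $N_{g'}\ge16N_g$, the supports force $|b|\ge6N_g\ge N$, and we are done. Otherwise make $e'$ active too. It lies in $H_e$, and $N_{e'}\ge N$. Since $g'\in Z_{e'}$ and $g\notin Z_{e'}$, we have $b=\pm k_{e'}+\text{const}$. Hence
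$$\sum_{|k_{e'}|\le2N_{e'}}\Big(1+\frac N{\langle b\rangle}\Big)\lesssim N_{e'}^d,$$
which is the factor allotted to $e'$ in (5.3).

**Type (b).** Let $v_*$ be the top of the bubble, and let $e$ be the only active chord. Orient both lines towards $v_*$. Their momenta satisfy $k+k'=b$ with $b$ frozen, and no other kernel depends on $k_e$. If $|b|>N$, or if the two speeds differ, Lemma 6 gives the gain.

In the remaining situation we are in case (C). Both lines have the same dispersion relation $\omega$, both labels are comparable to $N$, and $|b|\le N$. Here we rewrite the sum over $k_e$ *before* applying (5.4).

Let $k$ be the momentum of the covariance line. The second term in the bracket of (1.2) already has an extra factor $N^{-\alpha}$. For the first term, let $s>0$ be the time difference between the two endpoints, and use
$$2\sin(s\omega(k'))\cos(s\omega(k))=\sin\big(s(\omega(k')+\omega(k))\big)+\sin\big(s(\omega(k')-\omega(k))\big).$$
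The first summand is covered by the second part of Lemma 6.

Up to a factor depending only on time, the second summand contributes
$$\sum_{k+k'=b}A(k)A'(k')\sin\big(s(\omega(k')-\omega(k))\big).$$
The symbols $A,A'$ are even and of sizes $O(N^{2\rho-d})$ and $O(N^{-\alpha})$. Their Lipschitz constants are smaller than these sizes by a factor $N^{-1}$. This uses that $\chi$ is Lipschitz, and that the term vanishes unless $N\lesssim\Lambda$.

The sine changes sign when $k$ and $k'$ are exchanged. So the coefficient may be replaced by
$$\tfrac12\big(A(k)A'(k')-A(k')A'(k)\big)=O\Big(\frac{|b|}N\,N^{2\rho-d}N^{-\alpha}\Big),$$
which is supported in $|k|\lesssim N$. Now apply (5.4) and the first part of Lemma 6. Since $\frac{|b|}N\big(1+\frac N{\langle b\rangle}\big)\le2$, we again gain $N^{-\alpha}\log(2N)$. This proves (5.3).

### Step 4. Power counting

For dyadic $M\ge2$, the lines with $N_e\ge M$ form one of the graphs $\Gamma_n$. For a component $H$ of this graph, with $|H|\ge1$ lines, put
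$$\deg H=d\cdot\#\{\text{chords in }H\}-\sum_{e\in H}a_e-\alpha\,\mathbf 1_{\{H\text{ contains a selected chord}\}}.$$
The product in (5.3) is at most $\prod_M\prod_H2^{\deg H}$. So (5.1) follows from
$$\deg H\le-\eta_0|H|.\tag{5.5}$$

**Components with neither the root line nor a selected chord.** By the selection rule, the cycles $Z_e$ of the chords of $H$ share no line, and none of them is a bubble. Every line has $a_e\ge\alpha$, since $d-2\rho>\alpha$. A line on none of these cycles thus contributes at most $-\alpha$ to $\deg H$.

The Duhamel lines form a forest, so every cycle contains a covariance line. A cycle of length $\ell$ therefore contributes at most
$$d-(d-2\rho)-(\ell-1)\alpha=-2(\alpha-\rho)-(\ell-3)\alpha .$$
For $\ell\ge3$ this is at most a fixed negative multiple of $\ell$. For $\ell=2$ there are two possibilities. In case (A) the contribution is at most $2\rho-\alpha<0$. In case (C) both lines are covariance lines, and it equals $4\rho-d<0$. This proves (5.5) for these components.

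**All other components.** Let $H$ have $n_D$ Duhamel lines and $n_C$ covariance lines. Its Duhamel lines divide its vertices into $n_T$ trees, so it has $n_D+n_T$ vertices. Let $m$ count the children of vertices of $H$ that do not correspond to a line of $H$; slots are included. Counting children gives
$$n_D+2n_C+m\le p(n_D+n_T).\tag{5.6}$$
The number of chords in $H$ is $n_C-n_T+1$, plus one if $H$ contains the root line. Using (5.6) to eliminate $n_C$, we get
$$\deg H\le p\rho-\delta n_D-(d-p\rho)(n_T-1)-\rho m+\begin{cases}d-2\alpha-2\rho&\text{if $H$ contains the root line},\\-\alpha&\text{otherwise}.\end{cases}\tag{5.7}$$
Since $p\rho\le2(p-1)\rho<2\alpha$ and $d\ge3$, we have $d-p\rho\ge1$ and $2p\rho-d-\alpha\le-4\delta$. There are four cases.

1. If $H$ contains the root line, then $n_T\ge2$ and $\deg H\le-2\delta-\delta n_D-(n_T-2)$.
2. If it does not, and $n_T\ge2$, then $\deg H\le-4\delta-\delta n_D-(n_T-2)$.
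3. If $n_T=1$ and $m\ge1$, then $\deg H\le-\delta-\delta n_D$.
4. If $n_T=1$ and $m=0$, the vertices of $H$ form a full subtree without slots whose leaves are paired among themselves. By (P2), $n_D\ge n_0\ge2\rho/\delta$. So $\deg H\le\rho-\delta-\delta n_D\le-\delta-\delta n_D/2$.

In every case $\deg H\le-\frac\delta2(n_D+n_T)$. By (5.6), $|H|\le p(n_D+n_T)+1$. This proves (5.5) with $\eta_0$ depending only on $d,\alpha,p,\rho$, and completes the proof of Proposition 3. ∎

## 6. Removing the counterterm

We now prove the last sentence of Theorem 1. If $F$ is odd, every tree without slots has an odd number of leaves, so (2.1) vanishes.

Let $p=2$, and suppose that (B) holds or that $\rho<3\alpha/4$. We show that
$$I_j\gamma_{j,\Lambda}\ \text{ converges in }C^1([0,1]),\text{ to a limit independent of the cutoffs.}\tag{6.1}$$
Granting this, run Section 3 with the inputs
$$z_{j,\Lambda}=\pi_\Lambda S_j(\cdot)y_j+I_j\gamma_{j,\Lambda}.$$
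They converge in $X_1$ by (3.1) and (3.2). The counterterm cancels in (3.7), so we obtain Theorem 1 for (1.3) with $\gamma=0$.

Only finitely many shapes occur in (2.1). Each labelled term is independent of the cutoffs for large $\Lambda$. So it suffices to bound its contribution to $\partial_t^\nu I_j\gamma_{j,\Lambda}$, for $\nu=0,1$, by a negative power of the product of its labels.

This contribution is a sum of diagrams as in Section 5. There is now one copy of the tree and no root line. The root $o$ carries a factor $\sin(t-t_o)$ or $\cos(t-t_o)$. Condition (P1) holds, and (P2) holds at every vertex other than $o$, all of which are small. The number of leaves is $|\tau|+1$ and must be even. Together with (P1), this gives $|\tau|\ge3$.

Steps 2 and 3 apply unchanged. So does Step 4, except for its fourth case. That case now occurs only for $H=\Gamma$, where $n_D\ge2$. There (5.7) gives
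$$\deg\Gamma\le2\rho-\alpha-2\delta=4\rho-3\alpha.$$
If $\rho<3\alpha/4$, all degrees are negative, and (6.1) follows.

In case (B) we gain one more factor. The two lines at $o$ have momenta $\pm k$, different speeds $c_l\neq c_{l'}$, and labels comparable to some $N$. We claim that (5.3) holds with an additional factor $N^{-\alpha}$. This lowers the degree of $\Gamma$ to at most $4\rho-4\alpha<0$, and so proves (6.1).

We may assume that $N$ is large. On each time simplex, $t_o$ is the largest time, and the second largest time belongs to a child $v$ of $o$. The polynomial factor in (1.2) involves only the earlier time. So each term depends on $t_o$ only through $e^{i\Phi_ot_o}$, where
$$\Phi_o=\pm1\pm\omega_l(k)\pm\omega_{l'}(k),\qquad|\Phi_o|\gtrsim N^\alpha .$$
Integrate in $t_o$ first:
$$\int_{t_v}^te^{i\Phi_ot_o}\,dt_o=\frac{e^{i\Phi_ot}-e^{i\Phi_ot_v}}{i\Phi_o}.$$
This gives the factor $N^{-\alpha}$. The first term leaves the other phases unchanged. The second replaces $\Phi_v$ by $\Phi_v+\Phi_o$. If the line $ov$ has colour $l$, the effect is to replace its term $\pm\omega_l(k)$ in $\Phi_v$ by $\pm\omega_{l'}(k)\pm1$.

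Step 3 allows arbitrary constants in the phases, and arbitrary speeds on lines outside bubbles. It therefore still applies, provided that $o$ lies on no bubble and is never chosen as $v_*$.

If $o$ lay on a cycle of length two, the other endpoint would be a child vertex of $o$, and a noise child of each would be paired. The leaves below the remaining child of that vertex would then be paired among themselves. This is impossible if that child is a leaf, and contradicts (P2) otherwise.

In type (a), either $v_*$ meets at least three lines, or it meets two lines whose labels differ by a factor of at least $16$. Neither happens at $o$ in a nonzero term. This proves the claim and completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

The random variables in question lie in the Wiener chaoses of order at most three. By hypercontractivity and the Paley–Zygmund inequality, each exceeds half its $L^2$ norm in absolute value with probability bounded below. So it suffices to show that the $L^2$ norms diverge.

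**(a)** The second moment of the spatial mean of $u_\Lambda^{(1)}(t)$ is
$$2\sum_k\chi(k/\Lambda)^4\int_0^t\!\!\int_0^t\sin(t-s)\sin(t-s')\,C(s,s',k)^2\,ds\,ds'.$$
By (1.2) and the Riemann–Lebesgue lemma, the double integral is at least a positive constant times $\langle k\rangle^{4\rho-2d}$ for large $k$. The sum diverges when $\rho\ge d/4$. For $\alpha=1$ this divergence is due to Oh and Okamoto [13].

**(b)** Let $G$ be the integral of $\xi_2$ over $[0,1]\times\mathbb T^d$. In the scalar case use $\xi$, and drop the colour indices below. Then $G$ is a standard Gaussian, and
$$\mathbb E[G\,\Psi_{2,\Lambda}(s,x)]=1-\cos s=:g(s).$$
Wick's formula gives
$$\mathbb E\Big[G\int_{\mathbb T^d}u^{(2)}_\Lambda(t)\,dx\Big]=\mu\sum_k\chi(k/\Lambda)^2\,\tilde\chi(k/\Lambda)\int_0^t\sin(t-r)\,B_k(r)\,dr.\tag{7.1}$$
Here $\mu=1$ for either component of the system, $\mu=4$ in the scalar case, and
$$B_k(r)=\int_0^r\frac{\sin((r-s)\omega_2(k))}{\omega_2(k)}\,C_1(r,s,k)\,g(s)\,ds .$$

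Insert (1.2) and convert products of trigonometric functions to sums. For smooth $f$ with $f(0)=0$,
$$\int_0^r\sin(\Theta(r-s))f(s)\,ds=\frac{f(r)}\Theta+O(\Theta^{-2}).$$
Apply this to the leading term of (1.2), with $f(s)=sg(s)/2$. Integrate the other oscillating terms by parts once. For $c_1\neq c_2$ and large $k$ we find
$$B_k(r)=\langle k\rangle^{2\beta}\Big[\frac{r\,g(r)}{2\omega_1^2(\omega_2^2-\omega_1^2)}+O(\langle k\rangle^{-5\alpha})\Big].$$
In the scalar case we find
$$B_k(r)=\langle k\rangle^{2\beta}\Big[\frac{r\,g(r)+(1+\cos2r\omega)\int_0^rg}{8\omega^4}+O(\langle k\rangle^{-5\alpha})\Big].$$

In both cases, for large $k$, the integral in (7.1) has a fixed sign. Its absolute value is at least a positive constant times
$$\langle k\rangle^{2\beta-4\alpha}=\langle k\rangle^{2(\rho-\alpha)-d}.$$
So (7.1) diverges when $\rho\ge\alpha$. By Cauchy–Schwarz, so does the $L^2$ norm of the spatial mean of $u_\Lambda^{(2)}(t)$. ∎
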